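\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
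\newcommand{\pr}{\operatorname{pr}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mot}{{\operatorname{mot}}}
\newcommand{\ab}{{\operatorname{ab}}}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}
\title{When are pure motives abelian?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in positive characteristic, pure motives modulo $\ell$-adic homological equivalence form an abelian category if and only if all of Grothendieck's standard conjectures hold, the one of Hodge type included. Similarly, if Andr\'e's category of motives is abelian, then it is semi-simple, motivated cycles satisfy the Hodge--Riemann inequalities, and Galois acts semi-simply on $\ell$-adic cohomology. The geometric input is unconditional: every Andr\'e motive of pure weight is self-dual, up to a Tate twist.
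\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our purpose is to prove the following.

\begin{Thm}\label{T1}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\ell\ne p$. Suppose that the category of pure motives over $k$, with rational coefficients and modulo $\ell$-adic homological equivalence, is abelian. Then, for $\ell$-adic cohomology over every algebraically closed field of characteristic $p$, the standard conjectures of Lefschetz, K\"unneth and Hodge type are true, and homological equivalence agrees with numerical equivalence.
\end{Thm}

The converse is classical: one purpose of the standard conjectures \cite{gro,kleiman} was to produce an abelian category of motives through which cohomology factors. Theorem \ref{T1} says that nothing weaker will make homological motives abelian. Its hypothesis only asks for kernels and cokernels, and mentions neither semi-simplicity nor a sign.

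Here is what was known. By Jannsen \cite{jannsen}, homological motives are abelian \emph{and semi-simple} exactly when homological and numerical equivalence agree. Andr\'e observed that if they are abelian and the K\"unneth projectors are algebraic, then the conjecture of Lefschetz type holds (\cite[p.~44]{A}, see also \cite[\S 8.6]{BVK}). In characteristic $0$, Hodge theory then supplies the remaining conjectures. In characteristic $p$ the argument stops there.

\subsection{Andr\'e's category}
Barbieri-Viale and Kahn \cite{BVK} attach to a classical Weil cohomology $H$ its initial abelian enrichment $\sW_H^\ab$. They identify Andr\'e's category $\sM^A_H$, built on motivated correspondences, with the pseudo-abelian hull of the initial tight enrichment of $H$. They also show that the comparison functor $\sM_H^A\to \sW_H^\ab$ is an equivalence precisely when $\sM_H^A$ is abelian \cite[Th.~2]{BVK}. Andr\'e verified this condition in characteristic $0$ \cite[Th.~0.4]{A}. The next theorem determines its content in characteristic $p$. Write $Z=\End(\un)\subset \Q_\ell$ for the ring of intersection numbers of motivated cycles.

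\begin{Thm}\label{T2}
Let $k$ be algebraically closed of characteristic $p>0$, and let $H$ be $\ell$-adic cohomology. The following are equivalent:
\begin{enumerate}
\item[(i)] $\sM^A_H$ is abelian, i.e.\ $\sM_H^A\to \sW_H^\ab$ is an equivalence;
\item[(ii)] $\sM^A_H$ is abelian semi-simple;
\item[(iii)] $Z$ is a field, and has an ordering for which the standard conjecture of Hodge type holds for all motivated cycles.
\end{enumerate}
These conditions depend only on $p$ and $\ell$. They imply that the $\ell$-adic cohomology of any smooth projective variety over a finitely generated field of characteristic $p$ is a semi-simple Galois representation.
\end{Thm}

Both theorems have versions for motives modelled on a restricted class of varieties, and for other Weil cohomologies, such as crystalline cohomology over $\bar\F_p$: see Theorems \ref{thom} and \ref{tand}.

\subsection{Self-duality}
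The two theorems rest on an unconditional statement. A polarisation of $X$ defines a nondegenerate $(-1)^i$-symmetric form on $H^i(X)$, the \emph{Hodge form} of \S\ref{shodge}.

\begin{Thm}[see Theorem \ref{tself}]\label{T3}
The Hodge form is nondegenerate on the image of every motivated idempotent of $H^i(X,\Q_\ell)$.
\end{Thm}

Thus every motive of weight $0$ is orthogonal. A Tannakian category in which every object is orthogonal must be semi-simple (Lemma \ref{lcat}), and this is how ``abelian'' becomes ``semi-simple''.

Theorem \ref{T3} is extracted from the Lefschetz theorems. In Section \ref{s3} we show that an algebraic cycle cannot act on a primitive class as an imaginary quadratic multiple of a power of the polarisation: this would contradict Hard Lefschetz on a $\P^1$-bundle over a high power of an auxiliary variety. In Section \ref{s4} we pass from algebraic to motivated cycles by Cramer's rule. Section \ref{s5} contains the categorical arguments, and Section \ref{s6} changes the base field.

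\subsection{Related work}
The conjecture of Hodge type is classical for surfaces, and was proved by Ancona for abelian fourfolds \cite{ancona}. Milne deduced it for all abelian varieties from the Hodge conjecture for CM abelian varieties \cite{milne02}, a proof of which has now been given in \cite{openai}; see the report \cite{milne26}. For arbitrary varieties over $\bar\F_p$, the standard conjectures follow from the Tate conjecture together with the semi-simplicity of Frobenius \cite{milne20}. None of these results is used here. Other statements in which semi-simplicity comes out of a hypothesis that does not mention it are due to Beilinson \cite{beilinson} and Moonen \cite{moonen}, both in characteristic $0$.

Several of our tools are borrowed. Applying Hard Lefschetz to a projective bundle in order to study Chern classes is an idea of Bloch and Gieseker \cite{BG}. Writing morphisms as fractions with respect to the tensor product is in the spirit of O'Sullivan \cite{os}. The treatment of idempotents in \S\ref{sself} is Kaplansky's \cite{kap}, and the deformation argument in \S\ref{sproof} is Andr\'e's \cite{A,A2}.

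\subsection{Limits of the results}
We do not prove that either category is abelian, so the standard conjectures remain open. We do not compare different primes $\ell$. In characteristic $0$ our argument, like Andr\'e's, needs the K\"unneth projectors. Finally, $\sM_H^A$ is the $\Q$-linear category considered in \cite{BVK}: we do not extend scalars to the field of fractions of $Z$.

\section{Reminders on Weil cohomologies}

\subsection{Conventions}
The field $k$ is algebraically closed. A \emph{variety} is a smooth projective connected $k$-scheme. A \emph{polarisation} is the class $L$ of an ample line bundle. Products carry the sum of the polarisations of their factors.

We fix a Weil cohomology $H$ on all varieties, with values in finite-dimensional vector spaces over a field $K$ of characteristic $0$. We trivialise Tate twists in cohomology and write $\int$ for the trace map. A class is \emph{algebraic} if it is a $\Q$-linear combination of cycle classes. We always assume the following for a polarised variety $X$ of dimension $n$.
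\begin{itemize}
\item \emph{Hard Lefschetz}: $L^d:H^{n-d}(X)\to H^{n+d}(X)$ is bijective.
\item \emph{Weak Lefschetz}: if $W\subset X$ is a smooth hyperplane section, then $H^j(X)\to H^j(W)$ is bijective for $j<\dim W$.
\end{itemize}
By duality, the Gysin map is then bijective on $H^j(W)$ for $j>\dim W$. Both assertions extend to iterated smooth hyperplane sections. These hypotheses hold for $\ell$-adic cohomology; Hard Lefschetz is \cite[Th.~4.1.1]{weilII}.

As in \cite{BVK}, we call the standard conjectures Conditions A and B (Lefschetz type), C (algebraicity of the K\"unneth projectors), D (homological and numerical equivalence agree) and Hdg (Hodge type).

\begin{defn}
We say that $H$ is \emph{suitable} if it is $\ell$-adic cohomology, or if Condition C holds for all varieties.
\end{defn}

Over $\bar\F_p$, Condition C holds by Katz and Messing \cite{km}.

\subsection{The Hodge form}\label{shodge}
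Let $X$ be polarised, of dimension $n$. The operator $L$ is part of an $\mathfrak{sl}_2$-triple, with lowering operator ${}^c\Lambda$. A homogeneous class is \emph{primitive} if it is killed by ${}^c\Lambda$. For a class of degree $n-d$ with $d\ge0$, this means that it is killed by $L^{d+1}$. The Weyl element $w=e^Le^{-{}^c\Lambda}e^L$ acts by
\begin{equation}\label{eqw}
w\Bigl(\frac{L^ax}{a!}\Bigr)=(-1)^a\frac{L^{d-a}x}{(d-a)!}\qquad(x\in H^{n-d}(X)\text{ primitive}).
\end{equation}

\begin{defn}
The \emph{Hodge form} is given on $H^i(X)$ by
\[(x,y)=(-1)^{i(i-1)/2}\int x\cup wy,\]
classes of different degrees being orthogonal. We write $f^\dagger$ for the adjoint of $f\in\End_K(H^i(X))$, and $\delta_X=(1,1)=\int L^n/n!\in \Q_{>0}$.
\end{defn}

The Lefschetz decomposition is orthogonal for this form. If $x,y$ are primitive of degree $j=n-d$, then \eqref{eqw} gives
\begin{equation}\label{eqprim}
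(L^ax,L^ay)=\frac{a!}{(d-a)!}\,(-1)^{j(j-1)/2}\int x\cup y\cup L^d .
\end{equation}
So the Hodge form is nondegenerate and $(-1)^i$-symmetric on $H^i(X)$. Condition Hdg says that it is positive definite on primitive algebraic classes.

\begin{lemma}\label{lmult}
a) On a product, $(x\otimes x',y\otimes y')=(x,y)(x',y')$, and a tensor product of primitive classes is primitive.\\
b) Let $t=\sum a_\alpha\otimes b_\alpha\in H^i(X)\otimes H^i(X)$, and let $f$ be the endomorphism $y\mapsto\sum (b_\alpha,y)\,a_\alpha$ of $H^i(X)$. Then $\Tr(f^\dagger f)=(t,t)$.
\end{lemma}

\begin{proof}
a) The K\"unneth isomorphism is $\mathfrak{sl}_2$-equivariant. This gives the second claim, and shows that $w$ acts as $w\otimes w$. In bidegree $(i,i')$, the Koszul sign $(-1)^{ii'}$ is compensated by the identity $\binom{i+i'}2=\binom i2+\binom{i'}2+ii'$.

b) We have $f^\dagger z=(-1)^i\sum (a_\beta,z)\,b_\beta$. Hence
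\[\Tr(f^\dagger f)=(-1)^i\sum_{\alpha,\beta}(a_\beta,a_\alpha)(b_\alpha,b_\beta)=\sum_{\alpha,\beta}(a_\alpha,a_\beta)(b_\alpha,b_\beta)=(t,t).\qedhere\]
\end{proof}

\subsection{Motives}\label{smot}
Let $\sV$ be a class of varieties which contains $\Spec k$ and $\P^1$ and is stable under products. The \emph{motivated classes} modelled on $\sV$ form the smallest system of graded $\Q$-subalgebras $A_\mot(X)\subset H^{2*}(X)$, for $X\in\sV$, which
\begin{itemize}
\item is stable under pull-backs and push-forwards,
\item contains the algebraic classes, and
\item contains, for each polarised $X\in \sV$ of dimension $n$ and each $i\le n$, the class in $H^i(X)\otimes H^i(X)$ of the inverse of $L^{n-i}$.
\end{itemize}
See \cite[\S 2]{A}. The K\"unneth projectors, the projectors of the Lefschetz decomposition and the operators $w^{\pm1}$ are motivated. Hence so are the primitive components of a motivated class and the adjoint of a motivated endomorphism. In Lemma \ref{lmult} b), $t$ is motivated if and only if $f$ is. We set $Z=A_\mot(\Spec k)\subset K$. When $\sV$ is not mentioned, it is the class of all varieties.

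Let $\sM_H(\sV)$ and $\sM^A_H(\sV)$ be the categories of motives built respectively on algebraic and on motivated classes. They are rigid pseudo-abelian $\otimes$-categories, with $\End(\un)=\Q$ and $\End(\un)=Z$ respectively. On both, $H$ is a faithful $\otimes$-functor to graded $K$-vector spaces with the Koszul sign rule.

Every object is a direct summand of $h(X)(m)$ for a single $X\in \sV$. Indeed, a finite sum $\bigoplus h(X_a)(m_a)$ is a summand of $h(\prod X_a\times(\P^1)^N)(m)$ for appropriate $N$ and $m$.

\subsection{Specialisation}

\begin{lemma}\label{lspec}
Let $H$ be $\ell$-adic cohomology, and let $\xi_a\in H^*(X_a)$ be finitely many motivated (resp.\ algebraic) classes on polarised varieties over $k$. There are a prime $p\neq\ell$, equal to the characteristic of $k$ if this is positive, polarised varieties $X_a'$ over $\bar\F_p$, and isomorphisms $H^*(X_a)\simeq H^*(X_a')$ with the following properties. They respect $L$, cup-products and traces, and they carry the $\xi_a$ to motivated (resp.\ algebraic) classes. If $X_a$ comes from $\bar\F_p\subset k$, the isomorphism may be taken to be base change.
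\end{lemma}

\begin{proof}
The $\xi_a$ are built from finitely many varieties, morphisms, polarisations and algebraic classes. The last may be written in terms of Chern characters of vector bundles. Spread these data out over a connected scheme $S$ of finite type over $\Z[1/\ell]$, or over $\bar\F_p$ in characteristic $p$; in the latter case take constant models for varieties defined over $\bar\F_p$. The cohomology groups form lisse sheaves on $S$. Pull-backs, push-forwards, cup-products, the Lefschetz isomorphisms and their inverses are morphisms of such sheaves. Now compare the stalk at $\Spec k\to S$ with the stalk at a geometric closed point.
\end{proof}

\section{Imaginary eigenvalues}\label{s3}

In this section and the next we may and do extend scalars so that $K$ is algebraically closed. An element $\lambda\in K$ is called \emph{imaginary quadratic} if $\Q(\lambda)$ is an imaginary quadratic field. Projective bundles parametrise quotient lines.

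\subsection{Divisors}

\begin{prop}\label{pdiv}
Let $W$ be a variety of dimension $n$, let $L$ be an ample class on $W$ and let $L'$ be any divisor class. Suppose that $u\in H^{n-1}(W)$ is nonzero and that
\[L^2u=0,\qquad L'u=\lambda Lu .\]
Then $\lambda$ is not imaginary quadratic.
\end{prop}

\begin{proof}
Suppose that it is, and embed $E=\Q(\lambda)$ in $\C$. For $a=x+y\lambda\in E$, with $x,y\in\Q$, let $D_a$ be the rational divisor class $xL+yL'$. Then
\begin{equation}\label{eqDa}
D_au=aLu,\qquad D_aD_bu=0\qquad(a,b\in E).
\end{equation}
Since $(1,\lambda)$ is an $\R$-basis of $\C$, there is $\varepsilon>0$ such that $D_a$ is ample whenever $|a-1|<\varepsilon$.

Choose $N\ge1$ so that $\zeta=e^{2\pi i/(N+1)}$ satisfies $|\zeta-1|<\varepsilon$. Consider the polynomial
\[\Phi(a_1,\dots,a_N,b_1,\dots,b_N)=\int_0^1\prod_{j=1}^N\bigl((1-t)a_j+tb_j\bigr)\,dt .\]
It has rational coefficients and is affine in $b_1$. Moreover
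\[\Phi(1,\dots,1,z,\dots,z)=\frac{1+z+\dots+z^N}{N+1}\]
has a simple zero at $z=\zeta$. By symmetry in the indices $j$, at the point $(1,\dots,1,\zeta,\dots,\zeta)$ we therefore have $\Phi=0$ and $\partial\Phi/\partial b_1\ne0$. Replace $b_2,\dots,b_N$ by nearby elements of the dense subfield $E$, and solve the linear equation $\Phi=0$ for $b_1$. We obtain a zero $(a,b)\in E^{2N}$ of $\Phi$ all of whose coordinates are within $\varepsilon$ of $1$.

The rational classes
\[A=\sum_j\pr_j^*D_{a_j},\qquad B=\sum_j\pr_j^*D_{b_j}\]
are ample on $W^N$. As $\Phi$ is homogeneous, we may multiply $(a,b)$ by a positive integer and assume that $A$ and $B$ are the classes of ample line bundles. Let $P\to W^N$ be the $\P^1$-bundle associated with their direct sum. Its tautological class $\eta$ is ample, and $(\eta-A)(\eta-B)=0$. By induction,
\begin{equation}\label{eqeta}
\eta^{N+1}=h_N\,\eta-AB\,h_{N-1},\qquad\text{where } h_r=\sum_{s=0}^r A^sB^{r-s}.
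\end{equation}

Put $U=u^{\otimes N}\ne0$. By \eqref{eqDa}, every monomial of degree $N+1$ in $A$ and $B$ kills $U$. We also have the polynomial identity
\[h_N=(N+1)\int_0^1\bigl((1-t)A+tB\bigr)^N\,dt,\]
so \eqref{eqDa} gives
\[h_NU=(N+1)!\;\Phi(a,b)\,(Lu)^{\otimes N}=0 .\]
Hence $\eta^{N+1}U=0$ on $P$, by \eqref{eqeta}. But the pull-back of $U$ to $P$ is nonzero, of degree $N(n-1)=\dim P-(N+1)$. This contradicts Hard Lefschetz for $(P,\eta)$.
\end{proof}

\subsection{Cycles of any codimension}

\begin{prop}\label{pcyc}
Let $(Y,L)$ be a polarised variety of dimension $n$, and let $\gamma\in H^{2d}(Y)$ be algebraic, with $d\ge1$. Suppose that $u\in H^{n-d}(Y)$ is nonzero and primitive, and that $\gamma u=\mu L^du$. Then $\mu$ is not imaginary quadratic.
\end{prop}

\begin{proof}
Suppose that it is. The space $N$ with basis $u,Lu,\dots,L^du$ is stable under $L$ and $\gamma$. Both $L\gamma$ and $\gamma^2$ act on it by $0$.

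We first encode $\gamma$ in a vector bundle. The Chern character maps $K_0(Y)_\Q$ onto $CH^*(Y)_\Q$. So, after multiplying $\gamma$ by a positive integer, we can write $\gamma=\ch\sF-\ch\sF'$ for two vector bundles $\sF,\sF'$. For large $c$ and $r$, embed $\sF'$ as a subbundle of $\sO(cL)^{r}$, with quotient $\sG$. The bundle $\sE=(\sF\oplus\sG)(-cL)$ has rank $r$, and
\[\ch\sE=r+\gamma e^{-cL}.\]
Its Chern classes are polynomials in $L$ and $\gamma$, so they preserve $N$.

Let $\pi:P\to Y$ be the projective bundle of $\sE$, with tautological class $\tau$. We have
\[\sum_{a\ge0}\pi_*\tau^{r-1+a}=\exp\Bigl(\sum_{j\ge1}(j-1)!\,\ch_j\sE\Bigr),\]
and this class acts on $N$ as $1+(d-1)!\,\gamma$.

Set $e=d+r-1$, so that $\dim P=(n-d)+e$. The subspace $\bigoplus_{a<r}\tau^aN$ of $H^*(P)$ is stable under $L$ and $\tau$. Its part of highest degree is the line spanned by $v=\tau^{r-1}L^du$. Thus monomials of degree $e+1$ in $L$ and $\tau$ kill $u$, and those of degree $e$ send $u$ to multiples of $v$. We find these multiples by applying $\pi_*$:
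\[
\tau^bL^{e-b}u=
\begin{cases}
v&\text{if } b=r-1,\\
(d-1)!\,\mu\, v&\text{if } b=e,\\
0&\text{otherwise.}
\end{cases}
\]

Choose an integer $m>0$ such that $\eta=\tau+mL$ is ample. Then $\eta^{e+1}u=0$, and
\[\eta^{e-1}Lu=\binom{e-1}{r-1}m^{d-1}\,v,\qquad
\eta^eu=\Bigl(\binom e{r-1}m^d+(d-1)!\,\mu\Bigr)v .\]
Therefore $\eta^{e-1}(L-\lambda\eta)u=0$ for an imaginary quadratic $\lambda$.

Cut $P$ successively by $e-1$ general members of a very ample multiple of $\eta$. This gives a variety $W$ of dimension $n-d+1$, whose class is a nonzero multiple of $\eta^{e-1}$. By Weak Lefschetz, $u|_W\neq0$. The classes $(L-\lambda\eta)u|_W$ and $\eta^2u|_W$ have degree $>\dim W$ and their Gysin images vanish, so they are zero. This contradicts Proposition \ref{pdiv}, applied to the ample class $\eta$ and the divisor class $L$ on $W$.
\end{proof}

\section{Self-duality of motives}\label{s4}

Proposition \ref{pcyc} needs a genuine algebraic cycle. We shall make a motivated class algebraic by tensoring it with a class which has no effect on Hodge forms.

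\subsection{Denominators}

\begin{defn}
A \emph{denominator} is a pair $(T,\omega)$, where $T$ is a polarised variety and $\omega\in H^*(T)$ is a primitive class of even degree, such that $(\omega,\omega)=1$ and
\[\sigma_\omega=w\omega\otimes w\omega\in H^*(T\times T)\]
is algebraic. A class $\xi\in H^*(X)$ \emph{has a denominator} if $\xi\otimes\sigma_\omega$ is algebraic for some such pair.
\end{defn}

The class $\omega$ itself need not be algebraic. The pair $(\Spec k,1)$ is a denominator, and by Lemma \ref{lmult} a) a tensor product of denominators is a denominator. So any finite set of classes with denominators has a common one. It follows that classes with denominators form graded $\Q$-subalgebras which contain the algebraic classes and are stable under pull-backs and push-forwards.

\begin{prop}\label{pden}
If Condition C holds for all varieties, every motivated class has a denominator.
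\end{prop}

\begin{proof}
By the above, it suffices to treat the inverse of $L^{n-i}$, for a polarised variety $X$ of dimension $n$ and $i\le n$. Put
\[V=H^i(X)\oplus H^{i-2}(X)\oplus H^{i-4}(X)\oplus\cdots .\]
We may assume $V\neq 0$. Poincar\'e duality identifies $V^*$ with $wV\subset H^*(X)$. All classes in $V$ and $V^*$ have the same parity. Hence, on tensor products of copies of $V$ and $V^*$, a permutation of the factors of a power of $X$ acts as the usual permutation of tensors, up to a global sign.

Choose a basis $e_1,\dots,e_b$ of $V$ adapted to the Lefschetz decomposition. Let $\beta$ be the bilinear form on $V$ which equals $\int x\cup y\cup L^{n-j}$ on $H^j(X)$ and makes different degrees orthogonal. Let $\beta_{ac}=\beta(e_a,e_c)$. By Condition C, the tensors
\[\beta=\sum\beta_{ac}\,e_a^*\otimes e_c^*\qquad\text{and}\qquad\sum e_a\otimes e_a^*\]
are algebraic. The class we want is, up to sign, the component of degree $2i$ of
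\[\theta=\sum(\beta^{-1})_{ca}\,e_a\otimes e_c .\]

Let
\[\omega_0=\sum_{s\in\mathfrak S_b}\sgn(s)\,e_{s(1)}\otimes\dots\otimes e_{s(b)}\in H^*(X^b),\]
and define $\omega_0^*$ in the same way from the dual basis. On $(V^*\otimes V^*)^{\otimes b}$, consider the operation of taking the alternating sum over permutations of the $b$ left slots, and then over permutations of the $b$ right slots. Applied to $\beta^{\otimes b}$, it gives
\[b!\,\det(\beta_{ac})\;\omega_0^*\otimes\omega_0^* .\]
Applied to $\sum_{a,c}e_a\otimes e_c\otimes(e_a^*\otimes e_c^*)\otimes\beta^{\otimes(b-1)}$, it gives, by Cramer's rule,
\[(b-1)!\,\det(\beta_{ac})\;\theta\otimes\omega_0^*\otimes\omega_0^* .\]
Thus $\sigma=\det(\beta_{ac})\,\omega_0^*\otimes\omega_0^*$ and $\theta\otimes\sigma$ are both algebraic. It remains to see that $\sigma$ is a nonzero rational multiple of $\sigma_\omega$ for a denominator $(X^b,\omega)$.

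The class $\omega_0$ is homogeneous. Its degree is even: if $i$ is odd, then $\beta$ is symplectic, so $b$ is even. The operator ${}^c\Lambda$ is a nilpotent endomorphism of $V$; this is why the lower degrees were included in $V$. It acts on the line $K\omega_0$ by its trace, which is $0$. So $\omega_0$ is primitive.

Let $g$ be the determinant of the matrix $((e_a,e_c))$. By Lemma \ref{lmult} a), $(\omega_0,\omega_0)=b!\,g\ne0$. Let $\omega$ be a multiple of $\omega_0$ with $(\omega,\omega)=1$. The class $w\omega$ is an alternating tensor in $(V^*)^{\otimes b}$, hence a multiple of $\omega_0^*$. Pairing with $\omega_0\otimes\omega_0$, we find
\[w\omega\otimes w\omega=\pm\frac g{b!}\,\omega_0^*\otimes\omega_0^* .\]
Finally, the Lefschetz decomposition is orthogonal both for $\beta$ and for the Hodge form. By \eqref{eqprim}, the two forms differ on each summand by a nonzero rational factor. Hence $g/\det(\beta_{ac})\in\Q^*$, as required.
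\end{proof}

\subsection{Negative squares}
The primitive algebraic class $\pr_1^*\pt-\pr_2^*\pt$ on $\P^1\times\P^1$ has square $2$ for the Hodge form. Its $m$-th tensor power $\varphi_m$ is a primitive algebraic class of degree $2m$ on $(\P^1)^{2m}$, with $(\varphi_m,\varphi_m)=2^m$.

\begin{prop}\label{pneg}
Let $\xi\in H^{2m}(X)$, with $m>0$, be a primitive class which has a denominator. Then $(\xi,\xi)$ is not a negative rational number.
\end{prop}

\begin{proof}
Let $(T,\omega)$ be a denominator of $\xi$. We may assume $\xi\ne0$. Put
\[Y_1=X\times T,\quad u_1=\xi\otimes\omega,\qquad Y_2=(\P^1)^{2m}\times T,\quad u_2=\varphi_m\otimes\omega .\]
The classes $u_1,u_2$ are primitive, of the same even degree $j>0$, and
\[(u_1,u_1)=(\xi,\xi),\qquad(u_2,u_2)=2^m.\]

On $Y=Y_1\times Y_2$, consider $\gamma=wu_1\otimes wu_2$. Up to the order of the factors, it is $w\xi\otimes w\varphi_m\otimes\sigma_\omega$. On a primitive class, $w$ is a rational multiple of a power of $L$. So $\gamma$ is algebraic. Its codimension is $d=\dim Y-j\ge1$.

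The classes $v_1=u_1\otimes1$ and $v_2=1\otimes u_2$ span a plane of primitive classes in $H^j(Y)$, on which $w=L^d/d!$. We have
\[wv_1=\delta_{Y_2}\,wu_1\otimes\pt,\qquad wv_2=\delta_{Y_1}\,\pt\otimes\, wu_2 .\]
With $\epsilon=(-1)^{j/2}$, we also have $u_a\cup wu_a=\epsilon\,(u_a,u_a)\pt$. Therefore
\[\gamma v_1=\epsilon\,\frac{(\xi,\xi)}{\delta_{Y_1}}\,wv_2,\qquad\gamma v_2=\epsilon\,\frac{2^m}{\delta_{Y_2}}\,wv_1 .\]
So $w^{-1}\gamma$ preserves the plane, and its square there is the scalar
\[2^m(\xi,\xi)/\delta_{Y_1}\delta_{Y_2}.\]
If this were a negative rational number, an eigenvector would contradict Proposition \ref{pcyc}.
\end{proof}

Let $\Sigma\subset K$ be the set of finite sums $\sum r_a(\xi_a,\xi_a)$, where $r_a\in\Q_{>0}$ and the $\xi_a$ are motivated classes on polarised varieties $X_a$. It is closed under addition and, by Lemma \ref{lmult} a), under multiplication. It contains $\Q_{\ge0}$ and the square of every motivated class on $\Spec k$.

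\begin{cor}\label{csigma}
If $H$ is suitable, $\Sigma$ contains no negative rational number.
\end{cor}

\begin{proof}
In the $\ell$-adic case, Lemma \ref{lspec} reduces us to $k=\bar\F_p$. So we may assume Condition C. Suppose that $\sum r_a(\xi_a,\xi_a)$ is a negative rational number.

By \eqref{eqprim} we may take the $\xi_a$ primitive. Tensoring them with classes $\varphi_{m_a}$, we may take them all of the same positive degree. After multiplying by a positive integer, the $r_a\delta_{X_a}$ are integers. Repeating each $\xi_a$ that many times, we may assume $r_a=1/\delta_{X_a}$.

Then $\xi=\sum\pr_a^*\xi_a$ is a primitive motivated class on $\prod X_a$. Its summands are orthogonal, so Lemma \ref{lmult} a) gives
\[(\xi,\xi)=\Bigl(\prod_a\delta_{X_a}\Bigr)\sum_a r_a(\xi_a,\xi_a)\in\Q_{<0}.\]
This contradicts Propositions \ref{pden} and \ref{pneg}.
\end{proof}

\subsection{Idempotents}\label{sself}

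\begin{thm}\label{tself}
Let $H$ be suitable, let $X$ be a polarised variety, and let $e$ be a motivated idempotent endomorphism of $H^i(X)$. Then the Hodge form is nondegenerate on $\IM e$.
\end{thm}

\begin{proof}
Let $s$ be any motivated endomorphism of $V=H^i(X)$. We claim that $1+s^\dagger s$ is invertible. For $j\ge1$, let $\pi_j$ be the projector of $V^{\otimes j}$ onto the alternating tensors. It is motivated and self-adjoint, and it commutes with $s^{\otimes j}$. View $f_j=\pi_j\,s^{\otimes j}$ as a motivated endomorphism of $H^{ij}(X^j)$, equal to zero on the other K\"unneth components. Then
\[\det(1+s^\dagger s)=1+\sum_{j\ge1}\Tr\textstyle\bigwedge^j(s^\dagger s)\displaystyle=1+\sum_{j\ge1}\Tr(f_j^\dagger f_j).\]
By Lemma \ref{lmult} b), this lies in $1+\Sigma$. It is nonzero by Corollary \ref{csigma}, which proves the claim.

Now take $s=e-e^\dagger$, so that $s^\dagger=-s$. If $x\in\IM e$ is orthogonal to $\IM e$, then $ex=x$ and $e^\dagger x=0$. Hence $sx=x$ and $(1+s^\dagger s)x=0$, so $x=0$.
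\end{proof}

\section{From abelian to semi-simple}\label{s5}

\subsection{A lemma on $\otimes$-categories}

\begin{lemma}\label{lcat}
Let $\sA$ be a rigid abelian $\otimes$-category such that $\End(\un)$ is a field, and let $F$ be a faithful exact $\otimes$-functor from $\sA$ to finite-dimensional $K$-vector spaces. Suppose that every object $M$ carries a symmetric pairing $M\otimes M\to\un$ which is nondegenerate on $F(M)$. Then $\sA$ is semi-simple.
\end{lemma}

\begin{proof}
Objects have finite length, and $\un$ is simple \cite[Prop.~1.17]{DM}. By rigidity, $\Ext^1(M,N)=\Ext^1(M\otimes N^\vee,\un)$. So it suffices to show that every extension
\[0\to\un\to E\to S\to0\]
with $S$ simple is split. Suppose that one is not. Then $\un$ is the only nonzero proper subobject of $E$.

Choose a pairing on $E$ as in the statement. Pairing with $\un\subset E$ gives an epimorphism $E\to\un$, whose kernel $\un^\perp$ is nonzero and proper. Hence $\un^\perp=\un$. Therefore $S\simeq\un$, and $F(E)$ is a hyperbolic plane in which $F(\un)$ is an isotropic line.

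It follows that $\bigwedge^2E\simeq\un\otimes S\simeq\un$. Since the pairing identifies $E$ with $E^\vee$, the inclusion $\un\simeq\bigwedge^2E\subset E\otimes E$ defines a nonzero skew-adjoint endomorphism $s$ of $E$. In a hyperbolic basis whose first vector spans $F(\un)$, the matrix of $F(s)$ is $\operatorname{diag}(c,-c)$, with $c\ne0$. Thus $s$ preserves the subobject $\un$, and $c\in\End(\un)$. Then $(s+c)/2c$ is a projector of $E$ onto $\un$, a contradiction.
\end{proof}

\subsection{Motives of degree zero}
For the rest of this section $H$ is suitable, and $\sV$ is as in \S\ref{smot}.

\begin{prop}\label{pzero}
Let $\sM$ be $\sM_H(\sV)$ or $\sM^A_H(\sV)$, and suppose that $\sM$ is abelian.\\
a) $\End(\un)$ is a field, and $H$ is exact and conservative on $\sM$.\\
b) The full subcategory $\sM^0$ of motives whose cohomology is concentrated in degree $0$ is abelian semi-simple.
\end{prop}

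\begin{proof}
a) Since $H$ is faithful, a morphism which is invertible in cohomology is both a monomorphism and an epimorphism, hence invertible. This applies to the nonzero elements of $\End(\un)$. A faithful additive $\otimes$-functor between rigid abelian $\otimes$-categories, in both of which $\End(\un)$ is a field, is exact (\cite[Th.~2.4.1 and Rk.~2.4.2]{CEOP}, recalled in \cite[\S 2.3]{BVK}).

b) By a), $\sM^0$ is stable under subquotients, tensor products and duals. We verify the hypothesis of Lemma \ref{lcat}. Some care is needed, because Condition C is not assumed in the $\ell$-adic case.

Let $X\in\sV$ be polarised, of dimension $n$. The Lefschetz decomposition shows that
\[H^{\ge n+a}(X)=\sum_{b\ge\max(0,a)}\IM L^b\cap\Ker L^{b-a+1}.\]
With the appropriate Tate twists, the right-hand side makes sense in $\sM$. So $H^{\ge i}(X)$ is the cohomology of a subobject $h^{\ge i}(X)\subset h(X)$. The quotient $h^i(X)=h^{\ge i}(X)/h^{\ge i+1}(X)$ has cohomology $H^i(X)$.

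Inclusions between subobjects can be tested in cohomology. Hence $L$, the cup-product and the trace induce morphisms on the $h^i(X)$, and the morphisms $L^{n-i}:h^i(X)\to h^{2n-i}(X)(n-i)$ are invertible by a). By \eqref{eqw} and the Lefschetz decomposition, $w$ is a rational linear combination of composites of $L$ and of these inverses. The Hodge form on $H^{2m}(X)$ thus comes from a symmetric pairing on the object $h^{2m}(X)(m)$ of $\sM^0$.

Now let $M\in\sM^0$, and write it as the image of an idempotent $e$ of $h(X)(m)$. In cohomology, $\IM e\subset H^{2m}(X)$. So $M$ lies in $h^{\ge2m}(X)(m)$ and embeds in $h^{2m}(X)(m)$. The restriction of the pairing to $M$ is nondegenerate by Theorem \ref{tself}.
\end{proof}

\subsection{The two categories}

\begin{thm}\label{thom}
Suppose that $\sM_H(\sV)$ is abelian. Then every $X\in\sV$ which verifies Condition C verifies Conditions A, B, D and Hdg.
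\end{thm}

\begin{proof}
By Condition C, $h(X)=\bigoplus h^i(X)$. The Lefschetz isomorphisms are invertible in $\sM_H(\sV)$ by Proposition \ref{pzero} a). This gives B, hence A, and shows that $w^{\pm1}$ is algebraic.

Let $\xi\in H^{2m}(X)$ be a nonzero algebraic class. By Proposition \ref{pzero} b), the morphism $\xi:\un\to h^{2m}(X)(m)$ has a retraction. In other words, there is an algebraic class $\xi'$ with $\int\xi\cup\xi'=1$. This gives D.

It also shows that the Hodge form, which is $\Q$-valued on algebraic classes, is nondegenerate on them. It is positive semi-definite by Corollary \ref{csigma}, hence positive definite. This gives Hdg.
\end{proof}

\begin{thm}\label{tand}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\sM^A_H(\sV)$ is abelian;
\item[(ii)] $\sM^A_H(\sV)$ is abelian semi-simple;
\item[(iii)] $Z$ is a field, and has an ordering for which the Hodge form is positive definite on $A_\mot(X)$ for every polarised $X\in\sV$.
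\end{enumerate}
\end{thm}

\begin{proof}
(i) $\Rightarrow$ (ii). The K\"unneth projectors are motivated, so every object is functorially the sum of its components of pure degree. Hence $\un$ is injective by Proposition \ref{pzero} b). By rigidity, every object is injective.

(ii) $\Rightarrow$ (iii). By Proposition \ref{pzero} a), $Z$ is a field. Its subset $\Sigma\cap Z$ contains the squares and is closed under addition and multiplication. It does not contain $-1$, by Corollary \ref{csigma}. By Artin--Schreier theory it is contained in the set of nonnegative elements for some ordering of $Z$. For this ordering the Hodge form is positive semi-definite on $A_\mot(X)$. It is nondegenerate by semi-simplicity, as in the proof of Theorem \ref{thom}. So it is definite.

(iii) $\Rightarrow$ (ii). Motivated classes which are independent over $Z$ have a nonzero Gram determinant, so they are independent over $K$. Thus $\End(h(X))$ is finite-dimensional over $Z$. If $f$ lies in its radical, then $f^\dagger f$ is nilpotent, so it has trace $0$ on each $H^i(X)$. By Lemma \ref{lmult} b) and (iii), $f=0$. Therefore $\End(h(X))$ is semi-simple, and so is the endomorphism algebra of every summand of $h(X)(m)$. A pseudo-abelian linear category whose endomorphism algebras are finite-dimensional and semi-simple is abelian semi-simple \cite[Lemma~2]{jannsen}.

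(ii) $\Rightarrow$ (i) is trivial.
\end{proof}

By \eqref{eqprim}, definiteness in (iii) may be tested on primitive classes. So it is the conjecture of Hodge type for motivated cycles.

\section{Changing the base field}\label{s6}

In this section $k$ has characteristic $p>0$, $H$ is $\ell$-adic cohomology, and $\sV$ is the class of all varieties. We write $\F=\bar\F_p$.

\subsection{Proof of Theorem \ref{T1}}\label{sproof}
Suppose that $\sM_H$ is abelian over $k$, and let $X$ be a variety over $\F$. Then $X_k$ verifies Condition C by \cite{km}, hence all the standard conjectures by Theorem \ref{thom}. By Lemma \ref{lspec}, $X$ and $X\times X$ acquire no new algebraic classes over $k$. So the standard conjectures hold over $\F$. In particular, homological motives over $\F$ form a semi-simple abelian category \cite{jannsen}.

Now let $X$ be a polarised variety of dimension $n$ over any algebraically closed field $k'\supset\F$. Condition Hdg for $X$ follows from Lemma \ref{lspec}. Conditions B and Hdg imply all the others \cite{kleiman}, so it remains to prove B.

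Spread $X$ out to a smooth projective polarised family $\sX\to S$, where $S$ is smooth, connected and quasi-projective over $\F$. Let $g:\sY=\sX\times_S\sX\to S$. For $i\le n$, the inverses of $L^{n-i}$ on the fibres form a global section $\theta$ of the lisse sheaf $R^{2i}g_*\Q_\ell$.

By \cite[Th.~4.1]{dJ} there are a variety $Y$ over $\F$, a dense open subset $U\subset Y$ and an alteration $a:U\to\sY$. Consider the composite
\[\rho:H^{2i}(Y)\to H^{2i}(U)\xrightarrow{a_*}H^{2i}(\sY)\to H^0(S,R^{2i}g_*\Q_\ell).\]
The map $a_*$ is surjective, and so is the last map, by the degeneration of the Leray spectral sequence \cite{deligne68}. The cokernel of the first map has weights $>2i$, while the target of $\rho$ is pure of weight $2i$ \cite[\S 3.3]{weilII}. Hence $\rho$ is surjective.

Pick $s\in S(\F)$. The composite $\rho_s:H^{2i}(Y)\to H^{2i}(\sY_s)$ is induced by an algebraic correspondence, namely the restriction to $Y\times\sY_s$ of the class of the graph of $a$. The class $\theta_s$ lies in its image, and is algebraic by Condition B over $\F$. By semi-simplicity, $\theta_s=\rho_s(z)$ for an \emph{algebraic} class $z$ on $Y$. The sections $\theta$ and $\rho(z)$ agree at $s$, hence everywhere. So the inverse of $L^{n-i}$ on $X$ is the pull-back of the algebraic class $a_*(z|_U)$. This proves B.\qed

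\subsection{Proof of Theorem \ref{T2}}
The three conditions are equivalent by Theorem \ref{tand}. By Lemma \ref{lspec}, the ring $Z$ is the same over $k$ and over $\F$, and so is the set of numbers $(\xi,\xi)$ for $\xi$ motivated and nonzero. Hence (iii) does not depend on $k$. The last assertion is the next corollary.

\begin{cor}\label{cgal}
Suppose that $\sM^A_H$ is abelian. Then Galois acts semi-simply on the $\ell$-adic cohomology of every smooth projective scheme over a finitely generated field of characteristic $p$.
\end{cor}

\begin{proof}
We may replace the field by a finite extension. Suppose first that it is $\F_q$. We may assume the scheme geometrically connected and polarised over $\F_q$; let $X$ be the associated variety over $\F$. The Frobenius $F$ is an algebraic endomorphism of $H^i(X)$, and $(Fx,Fy)=q^i(x,y)$. So $F^\dagger=q^iF^{-1}$, and the finite-dimensional commutative algebra $Z[F]$ is stable under $\dagger$. If $f\in Z[F]$ is nilpotent, so is $f^\dagger f$. Then $\Tr(f^\dagger f)=0$, whence $f=0$ by Lemma \ref{lmult} b) and Theorem \ref{tand} (iii). Thus $Z[F]$ is reduced and $F$ is semi-simple.

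The passage to the general case is standard (compare \cite{fu}). The representation comes from a pure lisse sheaf on a normal scheme over a finite field. Let $G$ be the Zariski closure of its monodromy. The geometric monodromy group is normal in $G$ and reductive \cite[3.4.12]{weilII}. The image of a Frobenius element generates a Zariski dense subgroup of an open subgroup of the quotient, and it is semi-simple by the first case. Hence $G$ is reductive.
\end{proof}

\begin{rk}
Under the hypothesis of Theorem \ref{T1}, motivated classes are algebraic, so Corollary \ref{cgal} applies. Moreover, M.~Saito has shown that the standard conjectures imply Deligne's weight-monodromy conjecture in mixed characteristic \cite{saito}. So in residue characteristic $p$ this conjecture also follows if homological motives over $\bar\F_p$ form an abelian category.
\end{rk}

\end{document}
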